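\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbf{R}}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title[The Payne--P\'olya--Weinberger sum conjecture]
{The Payne--P\'olya--Weinberger sum conjecture\\ in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P15, 58C40}
\keywords{Laplacian, Dirichlet eigenvalues, universal inequality, Bessel functions}

\begin{abstract}
We estimate the ratio $(\lambda_2+\cdots+\lambda_{n+1})/\lambda_1$ of
Dirichlet eigenvalues of the Laplacian on a bounded domain in $\R^n$. We
first establish a general integral inequality in which each coordinate has
its own scale. From it we deduce that the ball maximizes the ratio for
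$n=2$ and $n=3$. For $n=2$ this is the conjecture of Payne, P\'olya and
Weinberger on $(\lambda_2+\lambda_3)/\lambda_1$. In every dimension we
obtain the upper bound $n+4-\frac{56}{81}(1+\frac n{12})^{-2/3}$, in which
the exponent $2/3$ is optimal.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $\Omega$ is a bounded domain in $\R^n$, $n\geq2$, with no
assumption on its boundary. We denote by
$0<\lambda_1<\lambda_2\leq\lambda_3\leq\cdots$ the eigenvalues, counted
with multiplicity, of the problem
\begin{equation}\label{prob}
\Delta u=-\lambda u\quad\text{in }\Omega,\qquad u\in H^1_0(\Omega),
\end{equation}
and by $j_{\nu,m}$ the $m$-th positive zero of the Bessel function $J_\nu$.

For planar domains, Payne, P\'olya and Weinberger \cite{PPW} proved in 1956
that $\lambda_2/\lambda_1\leq3$ and $(\lambda_2+\lambda_3)/\lambda_1\leq6$,
and they conjectured that the disk maximizes both ratios. Ashbaugh and
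Benguria \cite{AB1} proved the first conjecture in all dimensions. The
second is known as the sum conjecture. In dimension $n$ it reads
\begin{equation}\label{conj}
\frac{\lambda_2+\cdots+\lambda_{n+1}}{\lambda_1}
\leq n\,\frac{j_{n/2,1}^2}{j_{n/2-1,1}^2}.
\end{equation}

For $n=2$ the right side is about $5.0775$. The bound $6$ was lowered to
$3+\sqrt7$ by Brands \cite{B}, to $5.622$ by Hile and Protter \cite{HP}, to
$(15+\sqrt{345})/6$ by Marcellini \cite{M}, and to $5.3507$ by Chen and
Zheng \cite{CZ}. For arbitrary $n$, Cheng and Qi \cite{CQ} showed that, for
$1\leq i\leq n+2$,
\begin{equation}\label{cq}
\frac{\lambda_2+\cdots+\lambda_{n+1}}{\lambda_1}\leq
n+3+\frac{\lambda_1}{\lambda_i}
\qquad\text{provided that}\qquad
\frac{\lambda_2}{\lambda_1}\geq2-\frac{\lambda_1}{\lambda_i}.
\end{equation}
The cases $i=1,2$, where the proviso always holds, are due to Ashbaugh and
Benguria \cite{AB2}.

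More recently, following work of Wang and Xia \cite{WX}, Li, Tang and Zhang
\cite{LTZ} proved that the ball maximizes the harmonic mean of the numbers
$(\lambda_{i+1}-\lambda_1)/\lambda_1$, $1\leq i\leq n$. Inequality
\eqref{conj} is the stronger statement for their arithmetic mean, and it is
recorded as open in \cite{LTZ}. Sharp bounds for consecutive ratios
$\lambda_{m+1}/\lambda_m$ were obtained by Song and Zhang \cite{SZ} and by
Huang, Song, Zhou and Zou \cite{HSZZ}.

We prove a general inequality for \eqref{prob} and draw two consequences
from it. The first is the sum conjecture in the plane and in space.

\begin{theorem}\label{sharp}
Inequality \eqref{conj} holds for $n=2$ and $n=3$. That is,
\[
\frac{\lambda_2+\lambda_3}{\lambda_1}\leq\frac{2j_{1,1}^2}{j_{0,1}^2}
=5.077\ldots\quad(n=2),\qquad
\frac{\lambda_2+\lambda_3+\lambda_4}{\lambda_1}\leq
\frac{3j_{3/2,1}^2}{\pi^2}=6.137\ldots\quad(n=3).
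\]
Equality holds if and only if $\Omega$ is a ball up to a set of capacity
zero.
\end{theorem}

We do not prove \eqref{conj} for $n\geq4$. The second consequence, valid in
all dimensions, lowers the bound $n+4$ by an amount of the correct order.

\begin{theorem}\label{alldim}
For every $n\geq2$ and every bounded domain in $\R^n$,
\[
\frac{\lambda_2+\cdots+\lambda_{n+1}}{\lambda_1}
<n+4-\frac{56}{81}\Bigl(1+\frac n{12}\Bigr)^{-2/3}.
\]
\end{theorem}

\begin{remark}
The subtracted term is asymptotic to $(3.62\ldots)n^{-2/3}$. By the
expansion of $j_{\nu,1}$ for large $\nu$ \cite[(10.21.40)]{DLMF}, the ratio
for the ball is $n+4-(7.85\ldots)n^{-2/3}+O(1/n)$. So the exponent $2/3$
cannot be lowered.
\end{remark}

\begin{remark}
Write the ratio as $n+C$. Under its proviso, the bound in \eqref{cq} is at
least $n+5-\lambda_2/\lambda_1\geq n+4-C/n$, so it gains at most $4/n$ over
$n+4$. For $n\geq7$, Theorem \ref{alldim} gives $C<4n/(n+1)$ and therefore
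implies \eqref{cq}. For $n=2,3$, Theorem \ref{sharp} and \eqref{yang} below
give $\lambda_{n+2}<7\lambda_1$, so Theorem \ref{sharp} implies \eqref{cq}
without the proviso. For $n=4,5,6$, Theorem \ref{alldim} gives $7.430$,
$8.452$, $9.473$, against $7.186$, $8.226$, $9.260$ for the ball. These three
bounds are always below $n+3+\lambda_1/\lambda_2$, but we do not claim that
they contain the conditional cases of \eqref{cq}.
\end{remark}

Our starting point is the Bessel quotient $g$ of \cite{AB1} together with
the weight $1-g^2/g(1)^2$. This weight appears in an energy identity of
Song and Zhang \cite[Proposition 3.2]{SZ}, which extends a radial estimate
of \cite{LTZ}. Our argument reduces to that identity when the $n$ gaps
$\lambda_{i+1}-\lambda_1$ are equal. The new step is to stretch each
coordinate according to its gap, and to correct the trial functions and an
auxiliary vector field so that unequal gaps contribute with a favorable
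sign.

\section{Main results and proofs}

Let $u_1>0,u_2,\ldots$ be orthonormal eigenfunctions of \eqref{prob}, and
put $\mu_i=\lambda_{i+1}-\lambda_1$. For $y\in\R^n$ we write
\[
\sigma=|y|^2,\qquad d=1-\sigma,\qquad U=\{y:\sigma<1\}.
\]
The operators $\partial_i$ and $\Div$ act in $y$, and a prime denotes the
derivative in $\sigma$. We begin with the general inequality.

\begin{theorem}\label{general}
Let $a_1,\ldots,a_n>0$. Let $P_i=y_ih_i(\sigma)$, where $h_i$ is Lipschitz
on $[0,\infty)$ and is a positive constant on $[1,\infty)$. Let $\phi$ be a
function and $Y$ a vector field such that $\phi/d^2$ and $Y/d$ are smooth on
$\overline U$ and $\phi/d^2>0$ there. Define
\[
D=\sum_{i}\Bigl(\mu_iP_i^2-\sum_ja_j(\partial_jP_i)^2\Bigr)
+\mathbf 1_U\Bigl(\Div Y-\sum_i
\frac{(Y_i+\frac12a_i\partial_i\phi)^2}{a_i\phi}-\lambda_1\phi\Bigr).
\]
Then there are Cartesian coordinates $x_1,\ldots,x_n$ such that, with
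$y_i=\sqrt{a_i}\,x_i$,
\begin{equation}\label{gen}
\int_\Omega D\,u_1^2\leq0.
\end{equation}
\end{theorem}

\begin{proof}
We first choose the coordinates by a topological argument in the spirit of
\cite{We,AB4}. For $o\in\R^n$ and $Q\in O(n)$, put
$y_i=\sqrt{a_i}\,(Q(x-o))_i$ and
\[
F_{ij}(o,Q)=\int_\Omega P_iu_1u_j,\qquad1\leq j\leq i\leq n.
\]
Changing the sign of the $i$-th row of $Q$ changes the sign of the $F_{ij}$
with this $i$ and fixes the others. Thus $F$ is a section of a vector
bundle over $\R^n\times(\{\pm1\}^n\backslash O(n))$. The rank of the bundle
and the dimension of the base both equal $n(n+1)/2$.

Deform each $h_i$ linearly to $1$, and let $\bar x=\int_\Omega xu_1^2$. For
large $|o|$, $F_{i1}$ is a positive multiple of $(Q(\bar x-o))_i$ throughout
the deformation, so the zeros stay in a compact set. At the end,
\[
F_{i1}=\sqrt{a_i}\,(Q(\bar x-o))_i,\qquad
F_{ij}=\sqrt{a_i}\,(QV_j)_i\quad(j\geq2),\qquad V_j=\int_\Omega xu_1u_j.
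\]
Now deform $V_j$ to the basis vector $e_{j-1}$. The final section vanishes
exactly when $o=\bar x$ and $Q$ is upper triangular, hence diagonal. This is
a single point of the base. It is a transversal zero, because a
skew-symmetric matrix is determined by its entries below the diagonal. By
the homotopy invariance of the mod $2$ intersection number, $F$ has a zero.

We use the coordinates given by this zero and write $u=u_1$. The function
$P_iu\in H_0^1(\Omega)$ is orthogonal to $u_1,\ldots,u_i$, so the
Rayleigh--Ritz principle gives
\begin{equation}\label{rr}
\mu_i\int_\Omega P_i^2u^2\leq\int_\Omega\sum_ja_j(\partial_jP_i)^2u^2 .
\end{equation}
The extensions of $\phi$ and $Y$ by zero are Lipschitz. Testing
$-\sum a_i\partial_i^2u=\lambda_1u$ with $\phi u$, and integrating
$u^2\Div Y$ by parts, we get
\begin{align*}
\int_\Omega(\lambda_1\phi-\Div Y)u^2
&=\sum_i\int_\Omega\Bigl(a_i\phi(\partial_iu)^2
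+2\bigl(Y_i+\tfrac12a_i\partial_i\phi\bigr)u\,\partial_iu\Bigr)\\
&\geq-\sum_i\int_\Omega\mathbf 1_U
\frac{(Y_i+\frac12a_i\partial_i\phi)^2}{a_i\phi}\,u^2 .
\end{align*}
Together with \eqref{rr}, this is \eqref{gen}.
\end{proof}

We shall use two known inequalities. Both extend from smooth domains to all
bounded domains by exhaustion. The first is due to Ashbaugh and Benguria
\cite{AB3}, and the second to Yang (see \cite{A}):
\begin{gather}
\lambda_4/\lambda_2\leq j_{n/2,1}^2/j_{n/2-1,1}^2,\label{ab}\\
\lambda_{m+1}\leq\Bigl(1+\frac4n\Bigr)\frac1m\sum_{i=1}^m\lambda_i
\qquad(m\geq1).\label{yang}
\end{gather}

The proof of Theorem \ref{sharp} needs four lemmas. Until its end,
$n\in\{2,3\}$. Put $\alpha=j_{n/2-1,1}$, $\beta=j_{n/2,1}$ and
$\gamma=\beta^2-\alpha^2$. The only numerical input is the following pair
of values, rounded to six decimals:
\begin{equation}\label{values}
(\alpha^2,\beta^2)=(5.783186,\,14.681971)\ \ (n=2),\qquad
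(9.869604,\,20.190729)\ \ (n=3).
\end{equation}
For $N\in\{n,n+2\}$ and $\nu=N/2-1$, let
$z_N(\sigma)=\sigma^{-\nu/2}J_\nu(j_{\nu,1}\sqrt\sigma)$. It solves
$4\sigma z_N''+2Nz_N'+j_{\nu,1}^2z_N=0$. This equation and the product
formula for $J_\nu$ give
\begin{gather}
X_N:=-\frac{2z_N'}{z_N}=\frac2d+\rho_N,\qquad
\rho_N=\sum_{m\geq2}\frac2{j_{\nu,m}^2/j_{\nu,1}^2-\sigma},\label{rho}\\
2\sigma X_N'=\sigma X_N^2-NX_N+j_{\nu,1}^2.\label{ric}
\end{gather}
We omit the index when $N=n$. Let $h$ be the multiple of $z_{n+2}/z$ with
$h(1)=1$. Thus $rh(r^2)$ is the normalized quotient $g(r)$ of \cite{AB1}. On
$[0,1]$ set
\[
p=-2h',\quad \phi=1-\sigma h^2,\quad\psi=\frac{\phi}{d^2},\quad
\eta=\phi X-\phi',\quad\xi=\frac{\rho-\rho(0)}\sigma,\quad M=6+2\rho d.
\]

\begin{lemma}\label{ident}
The function $L=2\eta'-\phi X^2+\gamma h^2-4hh'-4\sigma h'^2$ satisfies
\[
L=nhp-n\phi\Bigl(\frac2d+\xi\Bigr),\qquad
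\sigma L+n(\eta-h^2)=\alpha^2\phi .
\]
\end{lemma}

\begin{proof}
The equations for $z$ and $z_{n+2}$ give
$4\sigma h''+(2n+4-4\sigma X)h'+(\gamma-2X)h=0$. Hence
\[
L=\phi(2X'-X^2)+h\bigl(4\sigma h''+(4-4\sigma X)h'+(\gamma-2X)h\bigr)
=\phi(2X'-X^2)+nhp.
\]
By \eqref{ric}, $\sigma(2X'-X^2)=\alpha^2-nX=-n\sigma(2/d+\xi)$. Since
$\eta-h^2=\phi X-\sigma hp$, both formulas follow.
\end{proof}

Next we compare $h$ with the polynomials $H_\theta=1+d/2+\theta d^2$. For
$n=2$, related estimates are derived from the same logarithmic derivatives
in \cite{HSZZ}.

\begin{lemma}\label{bessel}
Let $(\theta_-,\theta_+)=(0.045,0.055)$ if $n=2$, and $(0.027,0.041)$ if
$n=3$. On $[0,1]$ we have
\[
H_{\theta_-}\leq h\leq H_{\theta_+},\qquad
1+4\theta_-d\leq p\leq1+4\theta_+d,\qquad
\psi\geq\frac1{1+0.6\sigma}.
\]
Moreover $0<\rho(0)\leq\rho\leq3/2$. If $n=2$, then $0.09\leq\xi\leq0.109$.
If $n=3$, then $0.164\leq\xi\leq0.211$ and $\rho(0)>1.289$. The functions
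$\psi$ and $\eta/d$ are smooth on $[0,1]$.
\end{lemma}

\begin{proof}
Expanding \eqref{ric} at $\sigma=0$ and $\sigma=1$ gives, with
$j=j_{\nu,1}$,
\begin{equation}\label{ends}
\begin{aligned}
\rho_N(0)&=\frac{j^2}N-2,&\qquad\rho_N'(0)&=\frac{j^4}{N^2(N+2)}-2,\\
\rho_N(1)&=\frac N2,&\qquad\rho_N'(1)&=\frac{j^2-2N-N^2/4}6 .
\end{aligned}
\end{equation}
The Taylor coefficients of $\rho$ at $0$ are positive, so $\rho$ and $\xi$
increase. Their bounds follow from \eqref{values} and \eqref{ends}.

Let $k=p/h=\rho_{n+2}-\rho_n$. Then $k(1)=1$, so $\phi(1)=\phi'(1)=0$,
which gives the smoothness assertion. Watson's formula \cite[\S15.6]{Wa}
\[
\partial_\nu\log j_{\nu,m}
=2\int_0^\infty K_0(2j_{\nu,m}\sinh t)\,e^{-2\nu t}\,\mathrm dt
\]
and the monotonicity of $K_0$ show that $j_{\nu,m}/j_{\nu,1}$ decreases in
$\nu$ for $m\geq2$ (cf.\ \cite{AB1}). By \eqref{rho}, $k$ has positive
Taylor coefficients. The coefficients of $\chi=(1-k)/d$ are their tail sums,
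so $\chi$ is convex. By \eqref{ends}, to four decimals,
\[
(\chi(0),\chi'(0),\chi(1))=
\begin{cases}(0.2211,\ 0.0660,\ 0.3165),&n=2,\\
(0.2517,\ 0.0869,\ 0.3869),&n=3.\end{cases}
\]
Comparing $\chi$ with its tangent at $0$ and with its chord, we obtain
$\underline\chi\leq\chi\leq\overline\chi$, where
\[
(\underline\chi,\overline\chi)=
\begin{cases}(0.287-0.066d,\ \ 0.317-0.095d),&n=2,\\
(0.337-0.086d,\ \ 0.387-0.135d),&n=3.\end{cases}
\]
Put $k_\theta=-2H_\theta'/H_\theta=(1+4\theta d)/H_\theta$ and
$\chi_\theta=(1-k_\theta)/d=(\frac12-4\theta+\theta d)/H_\theta$. Multiplying
out, we find
\begin{align*}
H_{\theta_-}(\chi_{\theta_-}-\overline\chi)&\geq0.003-0.0185d+0.033d^2,&
H_{\theta_+}(\underline\chi-\chi_{\theta_+})&\geq0.007&&(n=2),\\
H_{\theta_-}(\chi_{\theta_-}-\overline\chi)&\geq0.005-0.0315d+0.057d^2,&
H_{\theta_+}(\underline\chi-\chi_{\theta_+})&\geq0.001&&(n=3).
\end{align*}
Both quadratics have negative discriminant. Hence
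$k_{\theta_-}\leq k\leq k_{\theta_+}$. Since $h=\exp(\frac12\int_\sigma^1k)$
and $p=kh$, the bounds for $h$ and $p$ follow. Finally,
\begin{equation}\label{phitheta}
\frac{1-\sigma H_\theta^2}{d^2}=\Bigl(\frac34-2\theta\Bigr)
+\Bigl(\frac14+\theta\Bigr)d+(\theta-\theta^2)d^2+\theta^2d^3 .
\end{equation}
For $\theta=0.055$ this is a lower bound for $\psi$. Its product with
$1+0.6\sigma=1.6-0.6d$ is concave on $[0,1]$, and equals $1.024$ at $d=0$
and $1$ at $d=1$.
\end{proof}

\begin{lemma}\label{corr}
Let $R=L-\frac15(\gamma\sigma-2)h-\frac35\sigma p-\frac\gamma{50}h^2$. The
equation
\[
Tw:=Mw-2d\,w'=R
\]
has a smooth solution on $[0,1]$. It satisfies $|w|\leq1/15$ if $n=2$, and
$|w|\leq1/8$ if $n=3$.
\end{lemma}

\begin{proof}
For $f\in C^1[0,1]$ we have $(z^2fd)'=-\frac12z^2\,Tf$. Hence $Tf\geq0$
implies $f\geq0$. Also $w=(2z^2d)^{-1}\int_\sigma^1z^2R$ is a solution, and
it is smooth because $z$ has a simple zero at $1$.

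By Lemma \ref{ident},
\[
R=nhp-n(1-\sigma h^2)\Bigl(\frac2d+\xi\Bigr)
-\frac15(\gamma\sigma-2)h-\frac35\sigma p-\frac\gamma{50}h^2 .
\]
Regard $h,p,\xi$ as independent variables in the ranges of Lemma
\ref{bessel}. This expression increases in $p$ and decreases in $\xi$. It
increases in $h$, because $1\leq h<1.6$ and $\gamma<10.4$ make its
$h$-derivative at least $2+8\sigma-2.1\sigma-0.7$. So $R_-\leq R\leq R_+$,
where $R_\pm$ is obtained by inserting $h=H_{\theta_\pm}$,
$p=1+4\theta_\pm d$ and the appropriate bound for $\xi$. By
\eqref{phitheta}, $R_\pm$ are polynomials in $d$. Their coefficients, to
four decimals, are
\[
\begin{array}{cc|rrrrrr}
&&1&d&d^2&d^3&d^4&d^5\\\hline
n=2&R_-&-0.1577&0.1239&-0.1786&-0.1479&-0.0178&-0.0004\\
&R_+&-0.1577&0.2599&-0.1233&-0.1505&-0.0220&-0.0005\\
n=3&R_-&0.5294&-0.7911&-0.8703&-0.2741&-0.0212&-0.0005\\
&R_+&0.5294&-0.4887&-0.7119&-0.2827&-0.0298&-0.0008
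\end{array}
\]
If $n=2$, then $-0.16+0.12d-0.35d^2\leq R\leq0.11$, so $|R|\leq0.4$. As
$M\geq6$, comparison with constants gives $|w|\leq1/15$.

If $n=3$, then $R\leq0.53$, so $w\leq1/8$. For $f=0.085-0.21d$, the bounds
$1.289\leq\rho\leq1.5$ give
\begin{align*}
Tf=0.51-1.68d+2\rho d(0.085-0.21d)&\leq0.51-1.425d-0.54d^2\\
&\leq0.52-0.8d-1.17d^2\leq R.
\end{align*}
Hence $w\geq f\geq-1/8$.
\end{proof}

The last lemma fixes the scales of the coordinates.

\begin{lemma}\label{range}
Suppose that $\mu_1+\cdots+\mu_n=n\gamma$ and $\lambda_1\leq\alpha^2$.
Define $a_i$ by $\mu_i=\gamma(49a_i+1)/50$. Then $\sum a_i=n$ and
$a_i\geq0.18$. Put
\[
b_i=a_i-1,\quad t_i=-\frac{b_i}{a_i},\quad\ell_i=\frac{b_i^2}{a_i},\quad
\Lambda=\sum_i\ell_i,\quad g_{ij}=\frac{(a_i-a_j)^2}{a_ia_j}.
\]
Then $\sum_jg_{ij}=n\ell_i+a_i\Lambda$. We have $\Lambda\leq2.5$ if $n=2$
and $\Lambda\leq4$ if $n=3$. For $i\neq j$,
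\[
\frac1{a_i}+\frac1{a_j}=t_i+t_j+2\leq6.27,\qquad
|t_i|+|t_j|\leq5.65,\qquad g_{ij}\leq6.
\]
\end{lemma}

\begin{proof}
Let $m_i=\mu_i/\gamma$ and $r=\beta^2/\alpha^2$. By \eqref{ab},
$\lambda_{n+1}\leq r\lambda_2$. Since $\lambda_1\leq\alpha^2$, this gives
\[
m_1\leq\cdots\leq m_n\leq1+rm_1,\qquad\textstyle\sum m_i=n.
\]
If $n=2$, then $m_1\geq1/(1+r)$ with $r<2.54$. So $(a_1,a_2)$ lies on the
segment from $(1,1)$ to $(0.26,1.74)$. If $n=3$, these conditions define a
triangle. Its vertices are $(1,1,1)$, the point with $m_2=m_3$ and
$m_1=1/(1+2r)$, and the point with $m_1=m_2=2/(2+r)$. As $r<2.0458$, the
point $(a_1,a_2,a_3)$ lies in the triangle with vertices
\[
(1,1,1),\qquad(0.18,1.41,1.41),\qquad(0.48,0.48,2.04).
\]
The functions $\Lambda=\sum1/a_i-n$ and $1/a_i+1/a_j$ are convex, so it is
enough to check their bounds at the vertices. In the same way
$a_1\geq0.18$, $a_2\geq0.48$ and $a_n\leq7.84a_1$, which give the other
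bounds. Finally,
$\sum_jg_{ij}=a_i(n+\Lambda)+n/a_i-2n=n\ell_i+a_i\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Dilate $\Omega$ so that $\sum_{i=1}^n\mu_i=n\gamma$. Then \eqref{conj} says
that $\lambda_1\geq\alpha^2$. We assume $\lambda_1\leq\alpha^2$, and show
that $\lambda_1=\alpha^2$ and that $\Omega$ is a ball up to capacity zero.

We apply Theorem \ref{general} with the $a_i$ of Lemma \ref{range} and
$\phi=1-\sigma h^2$. Put $\varepsilon=0.014$ and $\tau=0.0018$. For
$\sigma\leq1$ let
\begin{gather*}
h_i=h+\frac{t_i\sigma}{10},\qquad Y_i=y_i(a_i\eta+v_id),\\
v_i=\omega_i+\varepsilon G_i,\qquad
\omega_i=b_iw-\tau\Lambda\sigma,\qquad G_i=\sum_jg_{ij}y_j^2 .
\end{gather*}
For $\sigma\geq1$ let $h_i=1+t_i/10$, which is positive since $t_i>-1$.

\smallskip\noindent\emph{Step 1: $D>0$ for $\sigma>1$.}
Here $D=\sum\mu_ih_i^2y_i^2-\sum a_ih_i^2$. We have $\mu_i\geq8.7a_i$ and
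$a_ih_i^2=0.81a_i+0.18+0.01/a_i\geq0.36$, while
$\sum a_ih_i^2=n+\Lambda/100\leq3.04$. Hence $D\geq3.132-3.04>0$.

\smallskip\noindent\emph{Step 2: a formula for $D$ in $U$.}
Since $\partial_jP_i=h_i\delta_{ij}+2y_iy_jh_i'$, the first sum in $D$ is
\[
\sum_i\bigl(y_i^2(\mu_ih_i^2-4a_ih_ih_i')-a_ih_i^2\bigr)
-4\Bigl(\sum_ja_jy_j^2\Bigr)\Bigl(\sum_iy_i^2h_i'^2\Bigr).
\]
For the last product we use
\begin{gather*}
\Bigl(\sum_ja_jy_j^2\Bigr)\Bigl(\sum_iy_i^2h_i'^2\Bigr)
=\sigma\sum_ia_iy_i^2h_i'^2
-\sum_{i<j}(a_i-a_j)(h_i'^2-h_j'^2)y_i^2y_j^2,\\
(a_i-a_j)(h_i'^2-h_j'^2)=\frac{g_{ij}}{10}\Bigl(p-\frac{t_i+t_j}{10}\Bigr).
\end{gather*}
Now insert $\mu_i=\gamma(a_i-b_i/50)$, $a_it_i=-b_i$, $a_it_i^2=\ell_i$ and
$\sum b_i=0$. The first sum in $D$ becomes
\begin{equation}\label{Ppart}
\begin{aligned}
&-nh^2-\frac{\Lambda\sigma^2}{100}
+\sum_iy_i^2\Bigl(a_i(\gamma h^2-4hh'-4\sigma h'^2)+b_i(R-L)+\ell_iS_i\Bigr)\\
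&\qquad+\frac25\sum_{i<j}g_{ij}\Bigl(p-\frac{t_i+t_j}{10}\Bigr)y_i^2y_j^2,
\end{aligned}
\end{equation}
where
\[
S_i=\frac{\gamma\sigma^2-8\sigma}{100}+\frac{\gamma\sigma h}{250}
+\frac{\gamma t_i\sigma^2}{5000}.
\]
Since $Y_i+\frac12a_i\partial_i\phi=y_i(a_i\phi X+v_id)$ and $2+2Xd=M$, the
rest of $D$ is
\begin{equation}\label{Ypart}
n\eta-\lambda_1\phi+\sum_ia_iy_i^2(2\eta'-\phi X^2)
+\sum_i\bigl(d\,\partial_i(y_iv_i)-My_i^2v_i\bigr)
-\sum_i\frac{y_i^2v_i^2}{a_i\psi}.
\end{equation}
By Lemmas \ref{corr} and \ref{range}, the middle sum in \eqref{Ypart}
equals
\[
\sum_iy_i^2\Bigl(-b_iR+\tau\Lambda\bigl(M\sigma-(n+2)d\bigr)
+\varepsilon d(n\ell_i+a_i\Lambda)\Bigr)
-2\varepsilon M\sum_{i<j}g_{ij}y_i^2y_j^2 .
\]
We add \eqref{Ppart} and \eqref{Ypart}. By Lemma \ref{ident},
$n(\eta-h^2)+L\sum a_iy_i^2=\alpha^2\phi+L\sum b_iy_i^2$, so the terms
$b_iL$ and $b_iR$ cancel. Writing
$v_i^2=\omega_i^2+\varepsilon G_i(2\omega_i+\varepsilon G_i)$, we arrive at
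\begin{equation}\label{D}
D=(\alpha^2-\lambda_1)\phi+\sum_{i<j}A_{ij}\,g_{ij}y_i^2y_j^2
+\sum_iB_i\,y_i^2,
\end{equation}
where
\begin{align*}
A_{ij}&=\frac25\Bigl(p-\frac{t_i+t_j}{10}\Bigr)-2\varepsilon M
-\frac\varepsilon\psi\Bigl(\frac{2\omega_i+\varepsilon G_i}{a_i}
+\frac{2\omega_j+\varepsilon G_j}{a_j}\Bigr),\\
B_i&=\varepsilon d(n\ell_i+a_i\Lambda)
+\Lambda\Bigl(\tau M\sigma-\tau(n+2)d-\frac\sigma{100}\Bigr)
+\ell_iS_i-\frac{\omega_i^2}{a_i\psi}.
\end{align*}

\smallskip\noindent\emph{Step 3: $A_{ij}>0$.}
We have $2\omega_i/a_i\leq|t_i|/4$ and $G_i\leq6\sigma$. By Lemmas
\ref{bessel} and \ref{range}, the last parenthesis in $A_{ij}$, divided by
$\psi$, is at most
\[
(1+0.6\sigma)(1.4125+0.527\sigma)\leq1.42+1.7\sigma.
\]
Also $p\geq1+0.108d$, $t_i+t_j\leq4.27$ and $2M\leq12+6d$. Hence
\[
A_{ij}\geq0.2292+0.0432d-0.014(15.12+4.3d)=0.01752-0.017d>0.
\]

\smallskip\noindent\emph{Step 4: a lower bound for $B_i$.}
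From $\omega_i^2\leq\frac65b_i^2w^2+6\tau^2\Lambda^2\sigma^2$ and
$6\tau\Lambda/(a_i\psi)\leq0.384$ we get
\[
\frac{\omega_i^2}{a_i\psi}\leq\frac65\ell_iw^2(1+0.6\sigma)
+0.384\,\tau\Lambda\sigma .
\]
From $h\geq\frac32-\frac\sigma2$ and $t_i>-1$ we get
$S_i\geq\gamma(0.006\sigma+0.0078\sigma^2)-0.08\sigma$. Since
$(6-0.384)\tau>0.01$ and $\tau/\varepsilon=9/70$, it follows that
\begin{equation}\label{B}
\begin{aligned}
B_i\geq{}&\varepsilon d\bigl(n\ell_i+\Lambda(a_i-c)\bigr)\\
&+\ell_i\Bigl(\gamma(0.006\sigma+0.0078\sigma^2)-0.08\sigma
-\frac65w^2(1+0.6\sigma)\Bigr),
\end{aligned}
\end{equation}
where $c=\frac9{70}(n+2-2\rho(0)\sigma)\in(0,1)$. The identity
\[
4(1-c)a(a-c)+c^2(a-1)^2=\bigl((2-c)a-c\bigr)^2
\]
gives $a_i-c\geq-\kappa\ell_i$ with $\kappa=c^2/(4(1-c))$. The function
$\kappa$ is convex in $\sigma$. Its values at the endpoints show that
$\kappa\leq0.14$ if $n=2$, and $\kappa\leq0.29-0.25\sigma$ if $n=3$. So the
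first term of \eqref{B} is at least $1.65\,\varepsilon d\,\ell_i$ if $n=2$,
and at least $(1.84+\sigma)\,\varepsilon d\,\ell_i$ if $n=3$.

In the second term we use $\gamma\geq8.89$, $|w|\leq1/15$ for $n=2$, and
$\gamma\geq10.32$, $|w|\leq1/8$ for $n=3$. The result is
\[
B_i\geq\begin{cases}
\ell_i\,(0.017-0.053\sigma+0.069\sigma^2),&n=2,\\
\ell_i\,(0.007-0.0411\sigma+0.066\sigma^2),&n=3.
\end{cases}
\]
Both quadratics have negative discriminant. Hence $B_i\geq\delta\ell_i$ for
a constant $\delta>0$.

\smallskip\noindent\emph{Step 5: conclusion.}
By \eqref{D} and Steps 3 and 4,
\[
D\geq(\alpha^2-\lambda_1)\phi+\delta\sum_i\ell_iy_i^2\geq0\quad\text{in }U,
\]
and $D>0$ for $\sigma>1$. As $u_1>0$, \eqref{gen} forces $D=0$ almost
everywhere in $\Omega$. Therefore $\lambda_1=\alpha^2$, every $a_i$ equals
$1$, and $\Omega\subset U$. This proves \eqref{conj}.

Moreover, the extension of $u_1$ by zero now minimizes the Rayleigh quotient
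of $U$. So it is the first eigenfunction of $U$, which is positive in $U$.
Since it belongs to $H_0^1(\Omega)$, the set $U\setminus\Omega$ has capacity
zero. Conversely, a ball has $\lambda_2=\cdots=\lambda_{n+1}
=(\beta^2/\alpha^2)\lambda_1$, and removing a set of capacity zero does not
change the spectrum.
\end{proof}

For Theorem \ref{alldim} we use linear trial functions, and scales $a_i$
proportional to the squares of the gaps.

\begin{proof}[Proof of Theorem \ref{alldim}]
Let $\bar\mu=\frac1n\sum_{i=1}^n\mu_i$ and $s_i=\mu_i/\bar\mu$, so that
$\sum s_i=n$. If $n\bar\mu<3\lambda_1$ there is nothing to prove, so assume
$\lambda_1\leq n\bar\mu/3$. Then \eqref{yang} with $m=n$ gives
\[
(n^2+n+4)s_n\leq\frac{4n\lambda_1}{\bar\mu}+n^2+4n
\leq\frac73n^2+4n\leq\frac52(n^2+n+4).
\]
Thus $s_i\leq5/2$ for all $i$, and
\begin{equation}\label{tangent}
\sum_i(4s_i^3-18s_i^2)=-14n+\sum_i(s_i-1)^2(4s_i-10)\leq-14n.
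\end{equation}

Let $q>1$ solve $q^3-q=n/18$. Put $\Gamma=81(q^2-1)$ and $E=9q^2(q-1)$.
Dilate $\Omega$ so that $\bar\mu=n(81q^2-14)/\Gamma$. We apply Theorem
\ref{general} with
\[
a_i=s_i^2,\qquad\phi=d^2,\qquad Y_i=s_iy_i(9+Ed)d,\qquad P_i=c_iy_i,
\]
where $c_i>0$ is defined by $\mu_ic_i^2=81q^2-18s_i+4s_i^2$. Note that
$\mu_ic_i^2>\Gamma$, because $4s^2-18s+81>0$ for all $s$. By
\eqref{tangent},
\[
\sum_ia_ic_i^2=\frac1{\bar\mu}\sum_is_i(81q^2-18s_i+4s_i^2)\leq\Gamma .
\]
Hence $D>0$ for $\sigma>1$. In $U$ we have
\begin{align*}
\Div Y&=n(9+Ed)d-2(9+2Ed)\sum_is_iy_i^2,\\
\sum_i\frac{(Y_i+\frac12a_i\partial_i\phi)^2}{a_i\phi}
&=\sum_i(9+Ed-2s_i)^2y_i^2 .
\end{align*}
By the choice of $c_i$, the coefficient of $y_i^2$ in $D$ does not depend on
$i$. Using $n=18(q^3-q)$ in the last line, we obtain
\begin{align*}
D&\geq n(9+Ed)d-\lambda_1d^2+(1-d)\bigl(81q^2-(9+Ed)^2\bigr)-\Gamma\\
&=(9n-18E-\Gamma)d+\bigl(E(n+18-E)-\lambda_1\bigr)d^2+E^2d^3\\
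&=81(q-1)^2(q^2d-1)^2d+\bigl(81q^4(q^2-1)-\lambda_1\bigr)d^2 .
\end{align*}
If $\lambda_1\leq81q^4(q^2-1)$, then $D>0$ almost everywhere, contrary to
\eqref{gen}. Therefore
\[
\frac{\lambda_2+\cdots+\lambda_{n+1}}{\lambda_1}-n=\frac{n\bar\mu}{\lambda_1}
<\frac{n^2(81q^2-14)}{81^2q^4(q^2-1)^2}=4-\frac{56}{81q^2}.
\]
Finally, $3q\leq q^3+2$ and $q^3=q+n/18$ give $q^3\leq1+n/12$, and the
theorem follows.
\end{proof}

\end{document}
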